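\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}

\title[Generic translates and local uniformization]{Generic translates of valuations, and local uniformization in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

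\maketitle

\section{Introduction}

In \cite{Z}, Zariski showed that a valuation of a function field of characteristic $0$ is centered at a regular point of some model. In characteristic $p$ this problem of local uniformization is open from dimension four on. Two large families of valuations can be uniformized for every $p$. The first consists of the valuations of function fields of dimension at most three, treated by Cossart and Piltant \cite{CP1}, \cite{CP2}. The second consists of the Abhyankar valuations, treated by Knaf and Kuhlmann \cite{KK1}. In \cite{KK2} the second family was enlarged to the function fields that lie in the completion of an Abhyankar subfield.

Completion does not change the value group, and algebraic closure does not change the transcendence degree. The two operations together produce much more than either does separately. Already the completed algebraic closure of $k(t)$ contains function fields of every positive dimension, including ones whose value group is not finitely generated. In the present paper we solve the local uniformization problem for all function fields contained in the completed algebraic closure of a rank one member of either family. Neither their dimension nor $p$ is restricted, and no extension of the function field is made.

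Let $k$ be an infinite perfect field of characteristic $p>0$. By a {\em valued function field} we mean a finitely generated extension $F$ of $k$, with a real non-archimedean absolute value that is trivial on $k$. (The general problem reduces to valuations of rank one; see \cite{NS}.) We write $F^\circ$, $\wt F$, $\wh F$, $F^a$ for the valuation ring, the residue field, the completion and an algebraic closure. Put
$$c(F)=\trdeg_k F-\trdeg_k \wt F,\qquad d(F)=c(F)-\dim_\Qq (|F^*|\otimes\Qq).$$
Thus $F$ is Abhyankar when $d(F)=0$.

An {\em affine model} is a finitely generated $k$-subalgebra of $F^\circ$ with fraction field $F$. A {\em local model} is the localization of an affine model at the prime ideal $\{a:|a|<1\}$. We call $F$ {\em uniformizable} if for every affine model $A$ and every $0\neq h\in A$ there is a regular local model $R\supseteq A$ in which $h$ is a unit times a monomial in a regular system of parameters.

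\begin{thm}\label{main}
Let $L$ be a valued function field with $c(L)\leq 3$ or $d(L)=0$. Then every finitely generated extension of $k$ contained in $\wh{L^a}$ is uniformizable.
\end{thm}

For $L=k(t)$, this covers the valuations defined by substituting series $\sum a_it^{\gamma_i}$ for the coordinates of a variety, where the $\gamma_i$ are rational, tend to infinity, and have arbitrary denominators. The theorem also covers the valuations induced on a variety of any dimension by a real valuation of a Zariski dense formal germ of dimension at most three (Corollary \ref{formal}). In effect it replaces transcendence degree, in the known theorems, by a topological transcendence degree of the kind studied in \cite{T3}.

In dimension four, the method leaves only valuations for which all derivations are continuous.

\begin{thm}\label{four}
Let $F$ be a valued function field with $c(F)\leq 4$; for instance, $\trdeg_kF=4$. If $\wh F$ is not separable over $F$, then $F$ is uniformizable.
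\end{thm}

We do not solve the general problem, even for fourfolds. In every dimension, however, we reduce it (in the precise form of Definition \ref{U}) to valuations with separable completion. Indeed one can assume a bound on the derivations that depends only on the model to be uniformized; see Theorem \ref{reduction}.

These results may be compared with two others that hold in all dimensions. Temkin \cite{T1} uniformizes an arbitrary valuation, but after a purely inseparable extension of $F$. Cutkosky and Mourtada \cite{CM} reduce the multiplicity along a valuation when a suitable projection has no defect, assuming embedded local uniformization in lower dimension. Here there is no hypothesis on the defect.

The proof compares a valuation $v$ with its {\em generic translate} $w$, obtained by adding small generic increments to a system of \'etale coordinates. Over a polynomial ring, the translation is an automorphism of the formal completion of the model. Hence a uniformization of $w$ gives one of the Gauss extension of $v$. The increments can then be specialized to constants, giving a uniformization of $v$. On the other hand $w$ sees only a ball around the original point. If this ball contains a point defined over $L$, then $w$ is no more complicated than $L$.

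Moving a valuation to the generic point of a ball is the basic operation in Berkovich's homotopies \cite{B}. The use of a high power of a function to absorb the singularities of a model is familiar from the work of N\'eron, Tougeron and Elkik; see \cite{E}. The bound on derivations in Theorem \ref{reduction} amounts to a lower bound for the K\"ahler seminorm of \cite{T2}.

\section{Uniformization by admissible blow-ups}

In order to pass to formal completions, we need uniformizations given by an ideal that contains a power of a prescribed function. In this section we put the two known theorems in that form.

\subsection{Monomial local rings}

Let $R$ be a Noetherian local ring and $\pi\in\fm_R$. We say that $R$ is {\em $\pi$-monomial} if it is regular, and $\pi R$ is generated by a monomial in a regular system of parameters. This depends only on the ideal $\pi R$. Since a regular local ring is factorial, every divisor of $\pi$ is then also a unit times a monomial.

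\begin{lem}\label{completion}
$R$ is $\pi$-monomial if and only if its $\pi$-adic completion $R'$ is.
\end{lem}

\begin{proof}
The ring $R'$ is local and faithfully flat over $R$, and has the same completion at the maximal ideal. So $R$ is regular if and only if $R'$ is, and one implication is clear. Suppose $\pi R'=x_1^{e_1}\cdots x_d^{e_d}R'$, where $x$ is a regular system of parameters of $R'$. Choose $y_i\in R$ with $y_i\equiv x_i \bmod \pi^2R'$. Then $y$ is a regular system of parameters of $R'$, hence of $R$. If $e_i>0$ then $x_i$ divides $\pi$, so $y_i/x_i$ is a unit of $R'$. Thus $\pi R'=y^eR'$, and by faithful flatness $\pi R=y^eR$.
\end{proof}

Let $C$ be a Noetherian ring and $\pi\in C$. An ideal $J\subseteq C$ is {\em admissible} if it contains a power of $\pi$. Let $u$ be a multiplicative non-archimedean seminorm on $C$, with $u\leq 1$ and $0<u(\pi)<1$. Choose $h\in J$ with $u(h)$ maximal; then $u(h)>0$. The seminorm extends to the chart $C[J/h]\subseteq C[1/h]$ of the blow-up $\Bl_J(C)$. The prime ideal $\{u<1\}$ of this chart is the {\em center} of $u$. It does not depend on $h$ as a point of $\Bl_J(C)$, and it contains $\pi$. We denote its local ring by $C_{J,u}$.

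\begin{defn}\label{U}
Let $(F,v)$ be a valued function field, $A$ an affine model, and $\pi\in A$ with $0<|\pi|<1$. We say that $(A,\pi)$ is {\em uniformizable at $v$} if $A_{I,v}$ is $\pi$-monomial for some admissible ideal $I\subseteq A$.
\end{defn}

For a subring $C\subseteq F^\circ$, write $C_v$ for the localization of $C$ at $\{a:|a|<1\}$. Any local model containing $A$ has the form
$$R=A[g_1/f,\ldots,g_m/f]_v,\qquad f,g_i\in A.$$
We call such an $f$ a {\em denominator} for $R$.

\begin{lem}\label{denominator}
Let $R\supseteq A$ be a $\pi$-monomial local model, with a denominator that divides a power of $\pi$ in $R$. Then $(A,\pi)$ is uniformizable at $v$.
\end{lem}

\begin{proof}
If $\pi^M/f\in R$, then $R=A_{I,v}$ for $I=(f,g_1,\ldots,g_m,\pi^M)$.
\end{proof}

\subsection{The two known cases}

We quote the following results.

\begin{fact}[\cite{CP1}, \cite{CP2}, \cite{CJS}]\label{CP}
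Let $K$ be a finitely generated extension of $k$, let $F/K$ be a function field of transcendence degree at most $3$, and let $V\supseteq K$ be a valuation ring of $F$.

(1) Every finitely generated $K$-subalgebra of $V$ is contained in a regular local ring $R$, essentially of finite type over $K$, dominated by $V$, with fraction field $F$.

(2) Let $J\neq 0$ be an ideal of such a ring $R$. There is a finite sequence of blow-ups of $\Spec R$, with regular centers lying over the zero set of $J$, after which $J$ is generated at each point by a monomial in a regular system of parameters.
\end{fact}

Part (2) is principalization \cite[\S 4]{CP1}, followed by embedded resolution of the resulting divisor \cite{CJS}.

\begin{fact}[{\cite[Theorem 1.1]{KK1}}]\label{KK}
Let $F$ be a valued function field with $d(F)=0$, and let $Z$ be a finite set of nonzero elements of $F^\circ$. There is a regular local model, of dimension $\dim_\Qq(|F^*|\otimes\Qq)$, with a regular system of parameters in which every element of $Z$ is a unit times a monomial.
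\end{fact}

The separability hypothesis of \cite{KK1} on $\wt F/k$ holds since $k$ is perfect.

\begin{prop}\label{known}
Let $F,v,A,\pi$ be as in Definition \ref{U}. If $c(F)\leq 3$ or $d(F)=0$, then $(A,\pi)$ is uniformizable at $v$.
\end{prop}

\begin{proof}
Suppose first that $c(F)\leq 3$. Let $K\subseteq F$ be generated over $k$ by lifts of a transcendence basis of $\wt F/k$. Then $K\subseteq F^\circ$ and $\trdeg_KF\leq 3$. Fact \ref{CP}(1) gives a regular local model $R_0\supseteq A$, with some denominator $f_0$. Choose $M$ with $|\pi|^M<|f_0|$, and apply Fact \ref{CP}(2) to the ideal $\pi\cdot(f_0,\pi^M)$, whose zero set is that of $\pi$. Following the center of $v$, we obtain local models $R_0\subseteq\cdots\subseteq R_l$. In $R_l$ the ideal $(f_0,\pi^M)$ is principal, necessarily generated by $f_0$, and $\pi f_0$ is a unit times a monomial. So $R_l$ is $\pi$-monomial, and $f_0$ divides $\pi^M$ in $R_l$.

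Each step has the form $R_{i+1}=R_i[P/x]_v$, with $P$ an ideal containing $\pi$ and $x$. Let $f_i$ be a denominator for $R_i$. After multiplication by units, we may take $x=b_0/f_i^e$, and generators of $P$ of the form $b_j/f_i^e$, with $b_j\in A$. Then $f_{i+1}=f_ib_0=f_i^{e+1}x$ is a denominator for $R_{i+1}$, and $x$ divides $\pi$ in $R_{i+1}$. By induction, $f_l$ divides a power of $\pi f_0$ in $R_l$, and Lemma \ref{denominator} applies.

Now suppose $d(F)=0$. Apply Fact \ref{KK} to a set containing nonzero generators of $A$, and elements whose values span $|F^*|\otimes\Qq$. We obtain a regular local model $R\supseteq A$ with parameters $x_1,\ldots,x_r$ whose values are multiplicatively independent. Choose a denominator $f$ for $R$ with all $fx_i\in A$. Put $b=f\prod_i(fx_i)$, and choose $M$ with $|\pi|^M\leq|b|$.

Any nonzero $a\in R$ is a finite sum $\sum u_jx^{\alpha_j}$, with distinct exponents $\alpha_j$ and units $u_j\in R$. To see this, expand $a$ as a power series in $x$, and let the $x^{\alpha_j}$ be the minimal generators of the ideal generated by the monomials that occur. By faithful flatness $a=\sum u_jx^{\alpha_j}$ with $u_j\in R$; by minimality the $u_j$ are units. Write $\pi$ and $b$ in this way.

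We use Perron's algorithm (\cite{Z}, \cite{KK1}): any finite set of nonnegative elements of a totally ordered group isomorphic to $\Zz^r$ lies in the monoid generated by a basis of positive elements. It gives a basis $y_1,\ldots,y_r$ of the group of Laurent monomials in $x$, with $|y_i|<1$, such that the following are monomials in $y$ with nonnegative exponents:
\begin{itemize}
\item the $x_i$;
\item the ratio of each monomial of $\pi$ to the one of largest absolute value, and likewise for $b$;
\item the ratio of the $M$-th power of the largest monomial of $\pi$ to the largest monomial of $b$.
\end{itemize}
The maximal ideal of $R'=R[y]_v$ is generated by $y_1,\ldots,y_r$, and $R'$ has the same residue field as $R$. So $\dim R'=r$, and $R'$ is regular. By construction it is $\pi$-monomial, and $b$ divides $\pi^M$ in $R'$. The $y_i$ are Laurent monomials in $f,fx_1,\ldots,fx_r$, so a power of $b$ is a denominator for $R'$. Again Lemma \ref{denominator} applies.
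\end{proof}

\subsection{Removing Gauss variables}

Let $s=(s_1,\ldots,s_n)$ be indeterminates. The Gauss norm $\|\sum a_\alpha s^\alpha\|=\max|a_\alpha|$ defines a valuation of $F(s)$, with value group $|F^*|$ and residue field $\wt F(s)$.

\begin{prop}\label{special}
Let $F,v,A,\pi$ be as in Definition \ref{U}. If $(A[s],\pi)$ is uniformizable at the Gauss valuation, then $(A,\pi)$ is uniformizable at $v$.
\end{prop}

\begin{proof}
Let $J=(h_0,\ldots,h_m)\subseteq A[s]$ be an admissible ideal giving the uniformization. We may assume that some $h_i$ equals $\pi^M$, and that $\|h_0\|$ is maximal. Let $C=A[s][h_1/h_0,\ldots,h_m/h_0]$, and let $\fq\subseteq C$ be the center. Thus $C_\fq$ has a regular system of parameters $x_1,\ldots,x_d$ with $\pi=\epsilon x^e$, where $\epsilon$ is a unit.

We have $k(s)\subseteq C_\fq$, and the residue field $\kappa$ of $C_\fq$ lies between $k(s)$ and $\wt F(s)$. Since $k$ is perfect, $\wt F(s)$ is separable over $k(s)$, and hence so is $\kappa$. Consider the local homomorphism
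$$k(s)[X_1,\ldots,X_d]_{(X)}\to C_\fq,\qquad X_i\mapsto x_i.$$
It takes a regular system of parameters to a regular system of parameters, so it is flat. Its closed fiber is the separable extension $\kappa$ of $k(s)$. Hence it is essentially smooth. So there is $g\in C\setminus\fq$ such that $C'=C[1/g]$ contains $x_i,\epsilon,\epsilon^{-1}$, and is smooth over $k[s][X]$.

Since $k$ is infinite, $k^n$ is Zariski dense in $\wt F^n$. So for finitely many nonzero polynomials $\phi\in F[s]$, there is $\lambda\in k^n$ with $|\phi(\lambda)|=\|\phi\|$ for all of them. Apply this to $h_0$, and to the numerators and denominators of the $x_i$ and of a finite set of nonzero generators of $C'$ over $A[s]$. Evaluation at $\lambda$ is then an $A$-algebra homomorphism $C'\to F^\circ$. Let $\fp$ be the inverse image of the maximal ideal; it contains the $x_i$ and the $s_i-\lambda_i$. Put
$$R=C'_\fp/(s_1-\lambda_1,\ldots,s_n-\lambda_n).$$
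This is a local ring of a smooth $k[X]$-algebra, at a point over the origin. Hence $R$ is regular, and the $x_i$ form part of a regular system of parameters. So $R$ is a $\pi$-monomial local domain.

It remains to identify $R$. Since $\pi^M/h_0\in C$, we have $C[1/\pi]=A[s][1/(\pi h_0)]$. Therefore $R[1/\pi]$ is a nonzero localization of $A[1/(\pi h_0(\lambda))]$, and its map to $F$ is injective. As $R\subseteq R[1/\pi]$, evaluation identifies $R$ with
$$A[h_1(\lambda)/h_0(\lambda),\ldots,h_m(\lambda)/h_0(\lambda)]_v=A_{I,v},$$
where $I=(h_0(\lambda),\ldots,h_m(\lambda))$. This ideal contains $\pi^M$.
\end{proof}

\section{The generic translate}

\subsection{Charts and Taylor expansions}

\begin{defn}
Let $F/k$ be finitely generated, of transcendence degree $n$. A {\em chart} of $F$ is a triple $(A,\pi,t)$, where $A$ is a finitely generated $k$-algebra with fraction field $F$, $0\neq\pi\in A$, $t=(t_1,\ldots,t_n)\in A^n$, and $A[1/\pi]$ is \'etale over $k[t]$. A {\em point} of the chart is a real non-archimedean absolute value on $F$, trivial on $k$, with $A\subseteq F^\circ$ and $|\pi|<1$.
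\end{defn}

\begin{lem}\label{charts}
Let $(F,v)$ be a nontrivially valued function field, $A_0$ an affine model, and $0\neq h\in A_0$. Then $v$ is a point of a chart $(A,\pi,t)$ such that $A\supseteq A_0$, $h$ divides $\pi$ in $A$, and $A$ contains lifts of a transcendence basis of $\wt F/k$.
\end{lem}

\begin{proof}
Choose a separating transcendence basis $t$ of $F/k$. Replacing some $t_i$ by their inverses, we may take it in $F^\circ$. Let $A$ be generated by $A_0$, $t$ and the required lifts. It is \'etale over $k[t]$ after inverting some $g\neq 0$. Let $\pi$ be the product of $gh$ with a nonzero element of $A$ of absolute value $<1$.
\end{proof}

So to prove that $F$ is uniformizable, it suffices to show that $(A,\pi)$ is uniformizable at $v$ for the charts of Lemma \ref{charts}. (If $v$ is trivial, $F$ itself is a regular local model.)

Fix a chart. By \'etaleness there is a unique $k$-algebra homomorphism
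$$T:A[1/\pi]\to A[1/\pi][[S_1,\ldots,S_n]],\qquad T(a)=\sum_\alpha \partial^{(\alpha)}a\cdot S^\alpha,$$
with $T(t_i)=t_i+S_i$ and $T(a)\equiv a \bmod (S)$. The $\partial^{(\alpha)}$ are the Hasse derivatives with respect to $t$. We write $\partial_i=\partial/\partial t_i$ for those of order one. By uniqueness, translating by $S$ and then by $S'$ is the same as translating by $S+S'$. That is,
\begin{equation}\label{iterative}
T(\partial^{(\beta)}a)=\partial_S^{(\beta)}T(a).
\end{equation}

The next lemma is a form of Eisenstein's theorem on algebraic power series.

\begin{lem}\label{eisenstein}
There is an integer $N_0\geq 0$ such that $\pi^{N_0|\alpha|}\partial^{(\alpha)}A\subseteq A$ for all $\alpha$.
\end{lem}

\begin{proof}
Present the \'etale algebra $A[1/\pi]$ as $k[t][Y_1,\ldots,Y_m]/(f_1,\ldots,f_m)$, with invertible Jacobian matrix $(\partial f_i/\partial Y_j)$. Let $y$ be the image of $Y$, and write $T(y)=y+\eta$. Expand the equations $f_i(t+S,y+\eta)=0$, and multiply by the inverse of the Jacobian matrix. We obtain $\eta=\Phi(S,\eta)$, where $\Phi$ is a vector of polynomials over $A[1/\pi]$ whose monomials $S^\beta\eta^\gamma$ all satisfy $2|\beta|+|\gamma|\geq 2$.

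Choose $b\geq 0$ such that $\pi^b\Phi$ has coefficients in $A$. We claim that for $\alpha\neq0$, the coefficient of $S^\alpha$ in each $\eta_j$ lies in $\pi^{-b(2|\alpha|-1)}A$. A monomial $S^\beta\eta^\gamma$ contributes to this coefficient products of $|\gamma|$ earlier coefficients, of total degree $|\alpha|-|\beta|$. By induction, the exponent of $\pi$ in the denominator is at most
$$b\bigl(1+2(|\alpha|-|\beta|)-|\gamma|\bigr)\leq b(2|\alpha|-1).$$
This proves the claim.

For $a\in A$, the difference $T(a)-a$ is a polynomial in $S,\eta$ over $A[1/\pi]$, with no constant term. So for large $N_0$, the homomorphism $T$ maps a finite set of generators of $A$ into the ring $A[[\pi^{-N_0}S]]$. It then maps all of $A$ into this ring.
\end{proof}

We fix $N=N_0+2$. This number depends on the chart alone, and not on a valuation.

Let $B$ be the $\pi$-adic completion of $A[s]=A[s_1,\ldots,s_n]$. Substituting $S=\pi^Ns$ gives a homomorphism
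$$\tau:A\to B,\qquad \tau(a)=\sum_\alpha \pi^{N|\alpha|}\partial^{(\alpha)}a\cdot s^\alpha.$$

\begin{lem}\label{auto}
We have $\tau(a)\equiv a \bmod \pi^2B$. The map $\tau$ extends to an automorphism of $B$ fixing the $s_i$, and $\tau(\pi)\in\pi(1+\pi B)$.
\end{lem}

\begin{proof}
By Lemma \ref{eisenstein}, the coefficient of $s^\alpha$ in $\tau(a)$ lies in $\pi^{2|\alpha|}A$. This gives the congruence, and the statement about $\tau(\pi)$. Extend $\tau$ to $A[s]$ by $\tau(s_i)=s_i$. It maps $\pi^jA[s]$ into $\pi^jB$, so it extends to $B$ by continuity. It induces the identity on each $\pi^jB/\pi^{j+1}B$. Since $B$ is complete and separated, $\tau$ is bijective.
\end{proof}

\subsection{Transfer of uniformizations}

Let $v$ be a point of the chart, with absolute value $|\cdot|$. As $|\pi|<1$, the ring $B$ maps to the Tate algebra $\wh F\langle s\rangle$. The Gauss norm pulls back to a multiplicative seminorm $\|\cdot\|\leq 1$ on $B$.

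\begin{defn}
The {\em generic translate} $w$ of $v$ is defined by
\begin{equation}\label{w}
|a|_w=\|\tau(a)\|=\max_\alpha\, |\pi|^{N|\alpha|}\,|\partial^{(\alpha)}a| \qquad (a\in A).
\end{equation}
\end{defn}

This is multiplicative, and $|a|\leq|a|_w\leq 1$. So it extends to an absolute value on $F$. By Lemma \ref{auto} we have $|\pi|_w=|\pi|$, so $w$ is again a point of the chart. The map $\tau$ extends to an embedding of $(F,w)$ into the fraction field of $\wh F\langle s\rangle$.

\begin{prop}\label{transfer}
If $(A,\pi)$ is uniformizable at $w$, then it is uniformizable at $v$.
\end{prop}

\begin{proof}
The map $A[s]\to B$ is flat, and is an isomorphism modulo every power of $\pi$. In particular every admissible ideal of $B$ is extended from an admissible ideal of $A[s]$. Blow-ups commute with flat base change. Hence, for an admissible ideal $J\subseteq A[s]$ and a multiplicative non-archimedean seminorm $u\leq1$ on $B$ with $0<u(\pi)<1$,
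\begin{equation}\label{formalblow}
A[s]_{J,u}\ \text{ and }\ B_{JB,u}\ \text{ have the same $\pi$-adic completion.}
\end{equation}

Let $I\subseteq A$ be admissible, with $A_{I,w}$ $\pi$-monomial. Define $u(b)=\|\tau(b)\|$ for $b\in B$. The restriction of $u$ to $A$ is $w$. So the center of $u$ on $\Bl_{IA[s]}(A[s])=\Bl_I(A)\times\Aa^n$ lies over the center of $w$. Thus $A[s]_{IA[s],u}$ is a localization of $A_{I,w}[s]$ at a prime over the maximal ideal, and is $\pi$-monomial. By \eqref{formalblow} and Lemma \ref{completion}, so is $B_{IB,u}$.

The automorphism $\tau$ preserves the ideal $\pi B$, and induces an isomorphism
$$B_{IB,\,u}\cong B_{\tau(I)B,\,\|\cdot\|}.$$
The ideal $\tau(I)B$ is admissible, so it equals $JB$ for an admissible ideal $J$ of $A[s]$. By \eqref{formalblow} and Lemma \ref{completion} again, $A[s]_{J,\|\cdot\|}$ is $\pi$-monomial. On $A[s]$ the seminorm $\|\cdot\|$ is the Gauss extension of $v$. We conclude by Proposition \ref{special}.
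\end{proof}

\section{Invariants of the generic translate}

We will use Abhyankar's inequality: for an extension $F\subseteq F'$ of valued function fields,
$$\trdeg_FF'\geq\trdeg_{\wt F}\wt{F'}+\dim_\Qq\bigl((|F'^*|/|F^*|)\otimes\Qq\bigr).$$
It shows that $c(F)\leq c(F')$ and $0\leq d(F)\leq d(F')$. Both $c$ and $d$ are unchanged by finite extensions, and by Gauss extensions.

\subsection{Approximation of the coordinates}

\begin{prop}\label{approx}
Let $v$ be a point of a chart $(A,\pi,t)$, with generic translate $w$. Let $\Omega$ be a complete valued extension of $(F,v)$, and $L\subseteq\Omega$ a valued function field. Assume $L$ contains elements $q_1,\ldots,q_n,\varpi$ with
$$|t_i-q_i|\leq|\pi|^N=|\varpi|.$$
Then $c(F,w)\leq c(L)$ and $d(F,w)\leq d(L)$.
\end{prop}

\begin{proof}
We work in the fraction field of $\Omega\langle s\rangle$, whose residue field is $\wt\Omega(s)$. Put
$$\sigma_i=\frac{t_i-q_i+\pi^Ns_i}{\varpi}.$$
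The residue of $\sigma_i$ has the form $a_i+b_is_i$, with $a_i,b_i\in\wt\Omega$ and $b_i\neq0$. These residues are algebraically independent over $\wt L$, so $L(\sigma)$ is a Gauss extension of $L$. Now $\tau(t_i)=t_i+\pi^Ns_i=q_i+\varpi\sigma_i$. Hence $\tau$ embeds $(k(t),w)$ into $L(\sigma)$. Since $F$ is finite over $k(t)$, the inequalities follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F\subseteq\Omega=\wh{L^a}$, with induced valuation $v$, which we may assume nontrivial. Take a chart as in Lemma \ref{charts}. Since $L^a$ is dense in $\Omega$, it contains elements $q_i,\varpi$ as in Proposition \ref{approx}. Adjoining them to $L$ does not change $c(L)$ or $d(L)$. So $c(F,w)\leq 3$ or $d(F,w)=0$. By Proposition \ref{known}, $(A,\pi)$ is uniformizable at $w$. By Proposition \ref{transfer}, it is uniformizable at $v$.
\end{proof}

The proof shows slightly more: the field $L$ may vary with the chart. For a given chart, a single approximation of $t$ to within $|\pi|^N$ is enough.

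\begin{cor}
Let $L$ be as in Theorem \ref{main}, and let $K$ be any field with $k\subseteq K\subseteq\wh{L^a}$. Then $K^\circ$ is a directed union of smooth $k$-algebras.
\end{cor}

\begin{proof}
A finite subset of $K^\circ$ lies in a regular local model of the field it generates over $k$. Since $k$ is perfect, it then lies in a smooth affine model.
\end{proof}

\begin{cor}\label{formal}
Let $D\supseteq k$ be a complete Noetherian local domain of dimension at most $3$, with residue field finite over $k$. Give its fraction field a real valuation centered at the maximal ideal. Then every finitely generated extension of $k$ inside this field, or inside its completed algebraic closure, is uniformizable.
\end{cor}

\begin{proof}
The ring $D$ is finite over a power series ring $k[[x_1,\ldots,x_r]]$, with $r\leq3$. As $|x_i|<1$ and the absolute value is at most $1$ on $D$, every power series is the limit of its truncations. So $k[[x]]$ lies in the completion of $L=k(x)$, and $D$ lies in $\wh{L^a}$, which is complete and algebraically closed. Apply Theorem \ref{main}.
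\end{proof}

\begin{example}
Give $k(t)$ the $t$-adic valuation, and let $y=\sum_{i\geq1}t^{\,i+p^{-i}}$. Let $F$ be any function field with $k(t,y)\subseteq F\subseteq\wh{k(t)^a}$; its transcendence degree can be arbitrarily large. Then $t^{p^{-j}}\in\wh F$ for all $j$. Indeed, assume this for $j$. The terms of $y^{p^e}$ with $i\leq e+j$ lie in $\wh F$. Subtracting them and dividing by $t^{(e+j+1)p^e}$ leaves $t^{p^{-j-1}}$, up to an error of absolute value at most $|t|^{p^e}$. Now let $e\to\infty$.

Thus $|F^*|$ is not finitely generated, and $F$ does not lie in the completion of an Abhyankar function field. It is uniformizable by Theorem \ref{main}.
\end{example}

\subsection{Unbounded derivations}

\begin{lem}\label{gain}
Let $v$ be a point of a chart $(A,\pi,t)$, with generic translate $w$. Assume
$$|\pi|^{N|\alpha|}\,|\partial^{(\alpha)}a|\geq|a|$$
for some $0\neq a\in A$ and some $\alpha\neq0$. Then $c(F,w)\leq n-1$. If moreover $A$ contains lifts of a transcendence basis of the residue field of $v$, then $c(F,w)\leq c(F,v)-1$.
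\end{lem}

\begin{proof}
Let $\wt F$ be the residue field of $v$. By means of $\tau$, we view the residue field of $w$ as a subfield of $\wt F(s)$.

Among the finitely many indices at which the maximum in \eqref{w} is attained, choose $\beta$ with $|\beta|$ largest. By hypothesis $\beta\neq0$. Let $b=\pi^{N|\beta|}\partial^{(\beta)}a\in A$, so that $|b|=\|\tau(a)\|$. By \eqref{iterative},
$$\tau(b)=\bigl(\tau(\pi)/\pi\bigr)^{N|\beta|}\,\partial_s^{(\beta)}\tau(a).$$
The first factor has residue $1$. The second has constant term $b$, and its other coefficients have smaller absolute value, by the choice of $\beta$. So $\tau(a/b)$ has norm $1$, and has the same residue as $\tau(a)/b$. This residue is a polynomial in $s$ in which $s^\beta$ occurs, so it is transcendental over $\wt F$. The first assertion follows.

Since $\tau(z)\equiv z \bmod \pi^2B$ for $z\in A$, the residue field of $w$ also contains the image of $A$ in $\wt F$. This gives the second assertion.
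\end{proof}

\begin{lem}\label{separable}
Let $v$ be a point of a chart $(A,\pi,t)$, and assume
\begin{equation}\label{bounded}
|\partial_ia|\leq|\pi|^{-N}|a|\qquad (a\in A,\ 1\leq i\leq n).
\end{equation}
Then the same bound holds for all $a\in F$, and $\wh F$ is separable over $F$.
\end{lem}

\begin{proof}
The logarithmic derivative of $a/b$ is $\partial_ia/a-\partial_ib/b$, so the bound extends to $F$. Hence the $\partial_i$ extend by continuity to derivations of $\wh F$, with $\partial_it_j=\delta_{ij}$. So the $p$-basis $t$ of $F$ remains $p$-independent in $\wh F$. By MacLane's criterion, the extension is separable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
The valuation $v$ is nontrivial, as $\wh F\neq F$. Take a chart as in Lemma \ref{charts}. By Lemma \ref{separable}, the bound \eqref{bounded} fails. By Lemma \ref{gain}, $c(F,w)\leq3$. Apply Propositions \ref{known} and \ref{transfer}.
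\end{proof}

\subsection{The remaining valuations}

\begin{thm}\label{reduction}
Let $(A,\pi,t)$ be a chart of a function field of dimension $n$.

(1) If $(A,\pi)$ is uniformizable at every point satisfying \eqref{bounded}, then it is uniformizable at every point.

(2) If $n=4$, then $(A,\pi)$ is uniformizable at every point, except possibly those for which
$$|\partial^{(\alpha)}a|<|\pi|^{-N|\alpha|}\,|a|\qquad\text{for all }\ 0\neq a\in A,\ \alpha\neq0.$$
\end{thm}

\begin{proof}
(1) By \eqref{iterative} we have $\tau(\partial_ia)=\pi^{-N}\,\partial\tau(a)/\partial s_i$. Differentiation does not increase the Gauss norm, and $|\pi|_w=|\pi|$. So every generic translate satisfies \eqref{bounded}. Apply Proposition \ref{transfer}.

(2) At any other point, Lemma \ref{gain} gives $c(F,w)\leq3$. Apply Propositions \ref{known} and \ref{transfer}.
\end{proof}

The points left aside in (2) are equal to their own generic translates, so $\tau$ gives no information about them. However, the proof of Proposition \ref{transfer} uses little about $\tau$ beyond its being an automorphism of $B$ that preserves $\pi B$.

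\begin{question}
Let $(F,v)$ be a valued function field with $d(F)>0$, $A_0$ an affine model, and $0\neq h\in A_0$. Can one find a chart as in Lemma \ref{charts}, and a $k$-automorphism $\tau$ of $B$ preserving $\pi B$, such that $a\mapsto\|\tau(a)\|$ is a valuation $w$ of $F$ with $c(F,w)<c(F,v)$?
\end{question}

A positive answer for $n=4$ would uniformize all real valuations of fourfolds over $k$.

\end{document}
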